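# PPSZ beats $\pi^2/6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** PPSZ finds a satisfying assignment of a $k$-CNF formula with probability at least $2^{-(1-s_k)n-o(n)}$, where $s_k=(\pi^2/6+o(1))/k$. Scheder showed that $s_k$ can be replaced by $s_k+\epsilon_k$ for some $\epsilon_k>0$, but his $\epsilon_k$ is $o(1/k)$. We show that one can take $\epsilon_k=1/(1600k)$ for all large $k$, so the leading constant of PPSZ is strictly larger than $\pi^2/6$. For $k=3$ we prove success probability $1.30636^{-n}$ on uniquely satisfiable formulas and $1.30702^{-n}$ in general. These gains in the exponent are more than ten times the best previous ones. The algorithm is unchanged. The main idea is that the classical analysis is tight only if the indicators "$x$ is forced" are close to the gradient of a function on the hypercube.

## 1 Introduction

The $k$-SAT problem asks whether a CNF formula with $n$ variables and at most $k$ literals per clause is satisfiable. The algorithm of Paturi, Pudlák, Saks, and Zane [PPSZ] makes one pass over the variables in random order. It infers a value when it easily can, and guesses otherwise. We say that it has *savings* $s$ if, for all large $n$, it succeeds on every satisfiable input with probability at least $2^{-(1-s)n}$.

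For large $k$, the best possible savings of PPSZ are known to lie between $(\pi^2/6-o(1))/k$ and $(2+o(1))/k$. The lower constant comes from the original analysis. Scheder [Sch24] proved that this analysis is not tight for any fixed $k$, and named it as a shortcoming of the known methods that they leave the constant unchanged. This paper raises the constant.

### 1.1 PPSZ and its forced variables

A formula *$w$-implies* $x=b$ if some set of at most $w$ of its clauses implies $x=b$. PPSZ with strength $w$ visits the variables in a uniformly random order $\pi$. If the current formula $w$-implies a value for the current variable, the variable receives that value and is called *forced*. Otherwise it receives a uniformly random value.

For a satisfying assignment $\alpha$, let $\mathrm{Forced}(\alpha,\pi)$ count the forced variables in the run that produces $\alpha$. Then

$$\Pr[\text{PPSZ outputs }\alpha]=\mathbb E_\pi\big[2^{-n+\mathrm{Forced}(\alpha,\pi)}\big].\tag{1}$$

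This is nondecreasing in $w$, so it suffices to treat large constant $w$.

Put $d=k-1$. Let $Q=Q(p)$ be the least solution in $[0,1]$ of $Q=(1-p+pQ)^d$, and let

$$s_k=\int_0^1Q(p)\,dp .$$

Then $s_3=2-2\ln2$ and $s_k=(\pi^2/6+o(1))/k$. If $\alpha$ is the only solution, each variable is forced with probability at least $s_k-o(1)$ as $w\to\infty$ [PPSZ]. Jensen's inequality applied to (1) gives savings $s_k-o(1)$.

### 1.2 Earlier work

**Several solutions.** Hertli [Her11] extended the classical bound to all satisfiable formulas. We use the following refinement, for $k=3$ only. Throughout the paper,

$$\kappa=1-\frac1{2\ln2}=0.27865\ldots$$

**Theorem 1** (Scheder and Steinberger [SS]). *There are numbers $e_w$, tending to $1-s_3$ as $w\to\infty$, with the following property. Given a satisfiable 3-CNF formula, visit its variables in uniformly random order, and give each a value chosen uniformly among those that keep the formula satisfiable. Let $I$ count the steps at which both values are available. Then PPSZ with strength $w$ succeeds with probability at least $2^{-e_wn+(e_w-\kappa)\mathbb E I}$.*

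**Better savings.** Hertli [Her14] for Unique-3-SAT, and Hansen, Kaplan, Zamir, and Zwick [HKZZ] for every $k$, exceeded $s_k$ by modifying the algorithm. Scheder [Sch24] obtained savings $s_k+\epsilon_k$ for PPSZ itself, by evaluating (1) under a non-uniform distribution on orders. As he observes, the gains in both [HKZZ] and [Sch24] are $o(1/k)$. For $k=3$, the best analysis of PPSZ so far is by Jiang and Cai [JC], who refine [Sch21].

**Hard instances.** Pudlák, Scheder, and Talebanfard [PST] constructed formulas on which the savings are at most $(2+o(1))/k$.

**Subexponential algorithms.** Two preprints of October 2026, from OpenAI and from Anthropic, announce $2^{o(n)}$-time algorithms for 3-SAT; see [DL, Maj] for accounts. If correct, they supersede PPSZ as an asymptotic upper bound. They do not bear on the success probability of PPSZ, which is our subject. We claim no record for $k$-SAT itself.

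### 1.3 Main result

**Theorem 2.** *There is $k_0$ such that, for every $k\ge k_0$ and all $w\ge w_0(k)$, PPSZ has savings at least*

$$s_k+\frac1{1600\,k}$$

*on satisfiable $k$-CNF formulas. In particular, its savings exceed $1.6455/k$ for large $k$, whereas $\pi^2/6=1.6449\ldots$*

Combining this with [Sch24] for the finitely many $k<k_0$ gives an absolute constant $c>0$ such that the savings are at least $s_k+c/k$ for all $k\geq3$. By [PST], a gain of order $1/k$ is the most one can have. We do not compute $k_0$, and the exact leading constant remains open.

### 1.4 Three literals per clause

**Theorem 3.** *For all large $w$, PPSZ has savings at least $s_3+7.5\cdot10^{-4}$ on uniquely satisfiable 3-CNF formulas, and at least $s_3+1.4\cdot10^{-5}$ on all satisfiable 3-CNF formulas.*

The table lists $b$ for which the success probability is at least $b^{-n}$. The first two rows are taken from [JC]. The classical value is $1.3070319\ldots$

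| Analysis | Unique solution | General |
|---|---|---|
| Scheder | 1.306972377 | 1.307031594 |
| Jiang and Cai | 1.306969598 | 1.307031578 |
| Theorem 3 | **1.30636** | **1.30702** |

### 1.5 Organization

Section 2 proves the inequality that replaces Jensen's and explains how we use it. Section 3 recalls critical clause trees. Sections 4 and 5 prove Theorems 2 and 3. One case analysis is deferred to the appendix.

## 2 Overview of the method

Unless stated otherwise, $F$ is a $k$-CNF formula on a set $V$ of $n$ variables whose only solution is $(1,\dots,1)$.

We work with functions of a set $U\subseteq V$, thought of as the variables not yet visited. Variables in $U$ are *alive* and the others are *dead*. Write $1_y$ for the indicator of $y\in U$, and

$$\nabla_y\phi(U)=\phi(U\cup\{y\})-\phi(U\setminus\{y\}).$$

In expectations, each variable is alive independently with probability $p$. We put $r=1-p$, $\sigma^2=pr$ and $\xi_y=1_y-p$, so that

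$$\mathbb E[\xi_y\phi]=\sigma^2\,\mathbb E[\nabla_y\phi].\tag{2}$$

### 2.1 A potential in place of Jensen's inequality

Let $\ell_x(U)\ge1$ be the least number of clauses that imply $x=1$ once all variables outside $U\cup\{x\}$ are set to 1. Define

$$f_x(U)=\max\{0,\;1-\log_w\ell_x(U)\}.$$

This function is decreasing in $U$ and does not depend on $1_x$. It is at most the indicator that $x$ is forced when $U$ is the set of later variables. The logarithmic smoothing is needed only in Lemma 11.

For an order $\pi$ of a set $U$, let $\mathrm{sc}(\pi)=\sum_{x\in U}f_x(U_x)$, where $U_x$ is the set of variables after $x$. Define

$$\Phi(U)=\log_2\mathbb E_\pi\big[2^{\mathrm{sc}(\pi)}\big],\qquad g_x=\nabla_x\Phi,\qquad v_x=f_x-g_x,$$

where $\pi$ is a uniform order of $U$, and

$$L(p)=\frac1n\sum_{x\in V}\mathbb E\big[f_x+\kappa v_x^2\big].$$

**Lemma 4.** *If each variable is alive with probability $p_0$, then $\mathbb E\,\Phi\ge n\int_0^{p_0}L(p)\,dp$.*

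*Proof.* For $U\ne\emptyset$, conditioning on the first variable of $\pi$ gives

$$2^{\Phi(U)}=\frac1{|U|}\sum_{x\in U}2^{f_x(U)+\Phi(U\setminus\{x\})}.$$

Hence $\sum_{x\in U}(2^{v_x(U)}-1)=0$ for every $U$. Since $v_x$ does not depend on $1_x$, taking expectations gives $\sum_x\mathbb E[2^{v_x}-1]=0$ for $p>0$.

Inserting $x$ into an order adds a term of at most 1 to the score and increases no other term. Thus $g_x\le1$, and so $v_x\ge-1$. The function $(e^u-1-u)/u^2$ is increasing, so

$$2^v-1\ge(v+\kappa v^2)\ln2\qquad\text{for }v\ge-1,$$

with equality at $v=-1$. It follows that $\sum_x\mathbb E[v_x+\kappa v_x^2]\le0$, that is, $\sum_x\mathbb E g_x\ge nL(p)$. Finally, $\frac{d}{dp}\mathbb E\Phi=\sum_x\mathbb Eg_x$ and $\Phi(\emptyset)=0$. ∎

Conditioning on the first variable is also the starting point of Hertli's induction [Her11]. The next lemma uses the device from [PPSZ] of placing early the variables that isolate a solution.

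**Lemma 5.** *Let $F'$ be a $k$-CNF formula on $n$ variables with a solution $\alpha$. Suppose that setting a set $D$ of variables according to $\alpha$ leaves a uniquely satisfiable formula $F$, and let $L$ be the function associated with $F$. For $\eta\in[0,1]$, with $0^0=1$,*

$$\Pr[\text{PPSZ outputs }\alpha\text{ on }F']\ge\eta^{|D|}\,2^{-n+(n-|D|)\int_0^{1-\eta}L(p)\,dp}.$$

*Proof.* Generate the order by independent uniform times in $[0,1]$. With probability $\eta^{|D|}$, all of $D$ comes before time $\eta$. Independently, the set $U$ of variables of $F$ that come after time $\eta$ contains each variable with probability $1-\eta$, and is uniformly ordered. On the former event, the number of forced variables is at least the score of this order. Now apply (1), the inequality $\mathbb E2^{\Phi(U)}\ge2^{\mathbb E\Phi(U)}$, and Lemma 4. ∎

### 2.2 Why forcing is not a gradient: an informal sketch

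The first term of $L$ reproduces the classical bound. The second is at least $\kappa$ times the mean squared distance of $(f_x)_x$ from the set of gradients. Every gradient satisfies $\nabla_yg_x=\nabla_xg_y$, so we look for asymmetry in $f$.

Suppose $y$ occurs in the critical clause of $x$, but $x$ does not occur in that of $y$. Then $y$ has a large influence on $f_x$. If $x$ had a comparable influence on $f_y$, then $y$ would already be forced more often than the classical analysis predicts. We gain in either case.

Such pairs need not exist. Under parity constraints, for example, critical clauses come in symmetric blocks. In that case we take a mutual pair $x,y$ and a variable $z$ from a clause violated by flipping both. The pair $\{y,z\}$ influences $f_x$, and we show that $\{x,y\}$ typically has little influence on $f_z$. A gradient would make these two influences equal.

## 3 Critical clause trees and cuts

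This section restates tools from [PPSZ] and [Sch24] in the form we need.

Put $h=\lfloor\sqrt{\ln w}\rfloor$, and assume $h\ge3$ and $n\ge h+d$. We write $o_w(1)$ for a quantity that tends to 0 as $w\to\infty$ with $k$ fixed, uniformly in the formula, the variable and $p$.

For each nonempty $S\subseteq V$ with $|S|\le h$, choose a clause violated by the assignment that is 0 exactly on $S$. We say that such a clause is *violated by $S$*. Its positive variables lie in $S$, and there is at least one. Its negative variables lie outside $S$, and there are at most $d$.

Let $N(S)\subseteq V\setminus S$ be a set of exactly $d$ variables containing these negative variables. We write $N(x)$ and $N(x,y)=N(y,x)$ for sets of size one and two. The clause chosen for $\{x\}$ is a *critical clause* of $x$, and the elements of $N(x)$ are the *children* of $x$.

Define $\mathrm{Cut}_0(S)=0$ and

$$\mathrm{Cut}_{j+1}(S)=\prod_{z\in N(S)}\big(1-1_z+1_z\,\mathrm{Cut}_j(S\cup\{z\})\big).$$

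These functions are decreasing in $U$ and do not depend on the variables in $S$. Unfolding $\mathrm{Cut}_h(x)$ gives a complete $d$-ary tree of height $h$ whose nodes are labeled by variables, with no label repeated along a path from the root. We have $\mathrm{Cut}_h(x)=1$ exactly when every path from the root to a leaf has a non-root node with a dead label.

Let $Q_0=0$ and $Q_{j+1}=(r+pQ_j)^d$. Then $Q_j$ increases to the continuous function $Q$, uniformly in $p$ by Dini's theorem. We repeatedly use Harris's inequality [Har]: nonnegative decreasing functions of independent bits satisfy $\mathbb E\prod\phi_i\ge\prod\mathbb E\phi_i$.

Let $\bar f_x$ be the conditional expectation of $f_x$ given the status of all variables outside $N(x)$. For $y\in N(x)$, let $c_y$ be the same conditional expectation of $\mathrm{Cut}_{h-1}(x,y)$.

**Lemma 6.**

(a) $f_x\ge(1-o_w(1))\,\mathrm{Cut}_h(x)$.

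(b) *If the variables are alive independently with probabilities $p_z\le p$, then*
$$\mathbb E\,\mathrm{Cut}_{j+1}(S)\ge\prod_{z\in N(S)}(1-p_z+p_zQ_j)\ge Q_{j+1}.$$

(c) $\bar f_x\ge(1-o_w(1))\prod_{y\in N(x)}(r+pc_y)$. *Each $c_y$ is decreasing, and* $\mathbb Ec_y\ge Q_{h-1}$.

(d) *Giving a non-root node a fresh label, alive independently with probability $p$, does not increase the probability of a cut.*

*Proof.* (a) Take the at most $d^h$ clauses chosen at the inner nodes of the tree. Suppose an assignment satisfies them, sets $x$ to 0, and is 1 outside $U\cup\{x\}$. Whenever it is 0 on the labels $S$ of a path ending at an inner node, it is also 0 on some $z\in N(S)$, and this $z$ is alive. We thus obtain a path to a leaf with no dead non-root node. So $\mathrm{Cut}_h(x)=1$ implies $\ell_x\le d^h$, and $h\log_wd=o_w(1)$.

(b) Apply Harris's inequality and induction.

(c) Apply Harris's inequality to the children of $x$, with all other variables fixed, and use (a) and (b).

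(d) Let $z$ be the old label and $z'$ the new one, and fix all other labels. Separate the paths through the node from the remaining paths. The cut indicator is $\phi(1_z)\psi(1_z)$ before the change and $\phi(1_z)\psi(1_{z'})$ after it, with $\phi,\psi$ decreasing. Apply Harris's inequality. ∎

In particular,

$$\mathbb Ef_x\ge Q-o_w(1)\qquad\text{and}\qquad L\ge Q-o_w(1).\tag{3}$$

## 4 An improvement of order $1/k$

Fix a compact interval $T\subset(1,\infty)$, and let $p=t/d$ with $t\in T$. Let $q\in(0,1)$ solve $q=e^{-t(1-q)}$, and put

$$\rho=1-q,\qquad\Lambda=t\rho=\ln(1/q).$$

In this section $o(1)$ tends to 0 as $k\to\infty$, uniformly in $t\in T$, in the formula and in the variable. We take $w$ so large in terms of $k$ that every $o_w(1)$ is $o(1/k)$. Then $Q$, $Q_h$, $Q_{h-1}$ and $Q_{h-2}$ all equal $q+o(1)$.

We use the $p$-biased Fourier expansion [OD, Chapter 8], normalized as $\hat\phi(S)=\mathbb E\big[(\prod_{y\in S}\nabla_y)\phi\big]$. Parseval's identity then reads $\mathbb E\phi^2=\sum_S\sigma^{2|S|}\hat\phi(S)^2$. Define

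$$\delta_x=\mathbb Ef_x-q,\qquad I_x(y)=-\hat f_x(\{y\}),\qquad J_x(y,z)=-\hat f_x(\{y,z\}),$$

$$W_1(x)=\sigma^2\sum_{z\notin N(x)}I_x(z)^2,\qquad W_2(x)=\sigma^4\sum_{\{y,z\}\cap N(x)=\emptyset}J_x(y,z)^2 ,$$

where the last sum is over unordered pairs.

### 4.1 Three estimates for a single variable

The surplus $\delta_x$ controls every departure from an ideal tree that matters to us. First, variables other than the children have little influence unless $\delta_x$ is large.

**Lemma 7.** $W_1(x)+W_2(x)\le2\delta_x+o(1)$.

*Proof.* By Parseval's identity, the left side is at most $\operatorname{Var}\bar f_x$. By concavity, $\ln(r+pc)\ge(1-c)\ln r$ for $c\in[0,1]$. Lemma 6(c) therefore gives

$$\mathbb E\ln\bar f_x\ge d(1-Q_{h-1})\ln r-o(1)=\ln q-o(1).$$

For $u\in(0,1]$ we have

$$u-q-q\ln(u/q)\ge\tfrac12(u-q)^2.\tag{4}$$

Indeed, both sides vanish at $u=q$, and their derivatives are $(u-q)/u$ and $u-q$. Substituting $u=\bar f_x$ and taking expectations gives $\delta_x+o(1)\ge\frac12\mathbb E(\bar f_x-q)^2\ge\frac12\operatorname{Var}\bar f_x$. ∎

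Second, children seldom reappear as grandchildren. Put $O_y=N(x,y)\cap N(x)$ and $\theta_x=d^{-2}\sum_{y\in N(x)}|O_y|$.

**Lemma 8.** $\delta_x\ge\frac12q^2\Lambda^2\theta_x-o(1)$.

*Proof.* Use Lemma 6(d) to give fresh labels to all nodes of depth at least 2, except for the nodes of depth 2 with labels in $N(x)$. Let $\tau$ be the set of alive children, and let $A=r+pQ_{h-2}$, so that $A^d=Q_{h-1}$. Given $\tau$, the new tree is cut with probability

$$\prod_{y\in\tau}A^{d-|O_y|}\,Q_{h-2}^{|\tau\cap O_y|}=Q_{h-1}^{|\tau|}\,e^{X},\qquad X=\sum_{y\in\tau}\big(|\tau\cap O_y|\ln Q_{h-2}-|O_y|\ln A\big).$$

The weight $Q_{h-1}^{|\tau|}$ has mean $Q_h$. Under the reweighted distribution, the children are alive independently with probability $\tilde p=(tq+o(1))/d$. Since $y\notin O_y$ and $-d\ln A=\Lambda+o(1)$, the mean of $X$ under this distribution is

$$\tilde p\,(\tilde p\ln Q_{h-2}-\ln A)\,d^2\theta_x=tq\Lambda(1-tq)\theta_x+o(1).$$

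Jensen's inequality and $e^u\ge1+u$ give $\delta_x\ge tq^2\Lambda(1-tq)\theta_x-o(1)$. Finally, (4) at $u=1$ says that $1-tq\ge\rho/2$. ∎

Third, children and grandchildren have about the influence they would have in an ideal tree. Fix $Y\subseteq N(x)$ and sets $Z_y\subseteq N(x,y)\setminus N(x)$ for $y\in N(x)$, with $Z_y=\emptyset$ for $y\in Y$. Put

$$a_x=|Y|/d,\qquad b_x=d^{-2}\sum_y|Z_y|.$$

**Lemma 9.** *If $\mu,\lambda\ge0$, $\mu^2t\le0.01$ and $\lambda t\le0.1$, then*

$$a_x(\mu q\Lambda-0.51\mu^2t)+b_x(\lambda tq^2\Lambda-0.51\lambda^2t^2)$$

$$\le\ \delta_x+\mu\sigma^2\sum_{y\in Y}I_x(y)+\lambda\sigma^4\sum_{y}\sum_{z\in Z_y}J_x(y,z)+\lambda\sqrt{b_xt^3W_1(x)}+o(1).$$

*Proof.* Let $\tau$ be the set of alive children, and let $Z(\tau)=\bigcup_{y\in\tau}Z_y$. Define a distribution $\nu$ by the density

$$\prod_{y\in Y}(1-\mu\xi_y)\prod_{z\in Z(\tau)}(1-\lambda\xi_z)\ \le\ e^H,\qquad H=-\mu\sum_{y\in Y}\xi_y-\lambda\sum_{z\in Z(\tau)}\xi_z .$$

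Under $\nu$, the children are alive independently, with probability $p_y=p(1-\mu r)$ for $y\in Y$ and $p_y=p$ otherwise. Given $\tau$, the other variables are alive independently, with probability $p(1-\lambda r)$ on $Z(\tau)$ and $p$ elsewhere. We bound $\mathbb E_\nu f_x$ from both sides.

*Lower bound.* Let $\omega_y(\tau)$ be the conditional probability of $\mathrm{Cut}_{h-1}(x,y)$ given $\tau$ when, among the non-children, only $Z_y$ has the reduced probability. Given $\tau$, Harris's inequality and monotonicity bound the $\nu$-probability of $\mathrm{Cut}_h(x)$ below by $\prod_{y\in\tau}\omega_y(\tau)$.

Each $\omega_y$ is decreasing in $\tau$ and does not depend on $1_y$. A second application of Harris's inequality gives

$$\mathbb E_\nu\mathrm{Cut}_h(x)\ge\prod_{y\in N(x)}\big(1-p_y+p_y\,\mathbb E_\nu\omega_y\big).$$

By Lemma 6(b),

$$\mathbb E_\nu\omega_y\ge q^{1-\lambda|Z_y|/d}-o(1)\ge q+\lambda q\Lambda|Z_y|/d-o(1).$$

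Therefore

$$\mathbb E_\nu f_x\ge q\exp(a_x\mu\Lambda+b_x\lambda tq\Lambda)-o(1)\ge q+a_x\mu q\Lambda+b_x\lambda tq^2\Lambda-o(1).\tag{5}$$

*Upper bound.* Since $0\le f_x\le1$, $e^H-1-H\ge0$ and $\mathbb EH=0$,

$$\mathbb E_\nu f_x\le q+\delta_x+\mathbb E[f_xH]+(\mathbb Ee^H-1).\tag{6}$$

For $s\in[0,1]$ we have $\mathbb Ee^{-s\xi_z}\le\exp((1+o(1))s^2p/2)$. Condition on $\tau$, use $|Z(\tau)|\le\sum_{y\in\tau}|Z_y|$, and then average over $\tau\setminus Y$. This gives

$$\mathbb Ee^H\le\exp\Big(\frac{a_x\mu^2t}2+p\sum_y\big(e^{\lambda^2p|Z_y|/2}-1\big)\Big)+o(1)\le1+0.51\,(a_x\mu^2t+b_x\lambda^2t^2)+o(1).$$

In the last step we used $a_x+b_x\le1$, and $e^u-1\le1.003u$ for $0\le u\le0.0051$.

Next, $-\nabla_zf_x\ge0$, and the indicator of $z\in Z(\tau)$ is at most $\sum_{y:\,z\in Z_y}1_y$. Also $\mathbb E[-1_y\nabla_zf_x]=pI_x(z)+\sigma^2J_x(y,z)$. Hence (2) gives

$$\mathbb E[f_xH]\le\mu\sigma^2\sum_{y\in Y}I_x(y)+\lambda\sigma^4\sum_y\sum_{z\in Z_y}J_x(y,z)+\lambda p\sigma^2\sum_zm_zI_x(z),$$

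where $m_z$ counts the sets $Z_y$ that contain $z$. We have $m_z\le d$, so $\sum_zm_z^2\le b_xd^3$. By Cauchy–Schwarz, the last term is at most $\lambda\sqrt{b_xt^3W_1(x)}$. Comparing (5) with (6) proves the lemma. ∎

### 4.2 One-way arcs and good paths

An *arc* is a pair $(x,y)$ with $y\in N(x)$. These arcs form the critical clause graph of [Sch24]. An arc is *one-way* if $x\notin N(y)$.

A *path* is a triple $(x,y,z)$ with $y\in N(x)$ and $z\in N(x,y)$. It is *good* if $x\in N(y)$ and there is no arc, in either direction, between $z$ and $\{x,y\}$. Note that $(x,y,z)$ is a good path exactly when $(y,x,z)$ is.

For each $x$, let $Y$ consist of the endpoints of its one-way arcs, and let $Z_y=\{z:(x,y,z)\text{ is good}\}$. Let $a,b,\theta,\delta,W_1,W_2$ be the averages over $x$ of the corresponding quantities. There are $and$ one-way arcs and $bnd^2$ good paths. The numbers $a,b,\theta$ do not depend on $t$.

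**Lemma 10.** $3a+b+2\theta\ge1$.

*Proof.* There are $nd^2$ paths, and $and^2$ of them begin with a one-way arc. Among the others, at most $\theta nd^2$ have $z\in N(x)$. By the symmetry between $x$ and $y$, at most $\theta nd^2$ have $z\in N(y)$.

In any remaining path that is not good, $(z,x)$ or $(z,y)$ is a one-way arc. Given that arc, the third variable is a child of its endpoint and so has at most $d$ values. There are thus at most $2and^2$ such paths. ∎

### 4.3 Measuring the asymmetry

Let

$$\mathcal I=\frac{\sigma^2}n\sum_{(x,y)\text{ one-way}}I_x(y),\qquad\mathcal J=\frac{\sigma^4}n\sum_{(x,y,z)\text{ good}}J_x(y,z),\qquad R_j=\frac{\sigma^{2j}}n\sum_x\sum_{|S|=j}\hat v_x(S)^2 .$$

By Parseval's identity, $L\ge q+\delta+\kappa(R_1+R_2)$.

For $x\notin S$ we have $\hat f_x(S)=\hat v_x(S)+\hat\Phi(S\cup\{x\})$. Eliminating $\hat\Phi$ gives

$$I_x(y)=\hat v_y(\{x\})-\hat v_x(\{y\})+I_y(x),$$

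$$J_x(y,z)+J_y(x,z)=2\hat v_z(\{x,y\})-\hat v_x(\{y,z\})-\hat v_y(\{x,z\})+2J_z(x,y).$$

Sum the first identity over the one-way arcs. Sum the second over the $bnd^2/2$ pairs of good paths $(x,y,z),(y,x,z)$. Different pairs have different variable sets, because $z$ is the only variable of the three that has no arc to or from the other two. So no coefficient occurs twice in either sum.

Moreover, $I_y(x)$ contributes to $W_1(y)$ because $x\notin N(y)$, and $J_z(x,y)$ contributes to $W_2(z)$ because $x,y\notin N(z)$. Cauchy–Schwarz now yields

$$\mathcal I\le\sqrt{2atR_1}+\sqrt{atW_1},\qquad\mathcal J\le\sqrt{3bt^2R_2}+\sqrt{2bt^2W_2}.\tag{7}$$

Choose

$$K=5.761+0.863\,t,\qquad\mu=\frac{q\rho}{21},\qquad\lambda=\frac{q^2\rho}{2K}.$$

Since $q\rho\le1/4$ and $q\Lambda\le1/e$, the parameters $3\mu$ and $3\lambda$ satisfy the hypotheses of Lemma 9. Apply the lemma with them, average over $x$ using Cauchy–Schwarz on the square root, and divide by 3:

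$$a(\mu q\Lambda-1.53\mu^2t)+b(\lambda tq^2\Lambda-1.53\lambda^2t^2)\le\frac\delta3+\mu\mathcal I+\lambda\mathcal J+\lambda\sqrt{bt^3W_1}+o(1).\tag{8}$$

Insert (7), and apply $\sqrt{uv}\le\zeta v+u/(4\zeta)$ to each square root:

$$\begin{aligned}
\mu\sqrt{2atR_1}&\le\kappa R_1+1.795\,a\mu^2t,\\
\mu\sqrt{atW_1}&\le0.035\,W_1+7.143\,a\mu^2t,\\
\lambda\sqrt{3bt^2R_2}&\le\kappa R_2+2.692\,b\lambda^2t^2,\\
\lambda\sqrt{2bt^2W_2}&\le0.325\,W_2+1.539\,b\lambda^2t^2,\\
\lambda\sqrt{bt^3W_1}&\le0.29\,W_1+0.863\,b\lambda^2t^3 .
\end{aligned}$$

By Lemma 7, $0.325(W_1+W_2)\le0.65\,\delta+o(1)$. So (8) becomes

$$\tfrac{59}{60}\delta+\kappa(R_1+R_2)\ge a(\mu q\Lambda-10.5\mu^2t)+b(\lambda tq^2\Lambda-K\lambda^2t^2)-o(1).$$

Apply Lemma 8 to the remaining $\delta/60$, and substitute the values of $\mu$ and $\lambda$. We obtain

$$L(t/d)\ge Q(t/d)+a\,\frac{q^2\rho\Lambda}{42}+b\,\frac{q^4\Lambda^2}{4K}+\theta\,\frac{q^2\Lambda^2}{120}-o(1).\tag{9}$$

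### 4.4 Integrating the gain

From $t=\Lambda/\rho$ we get

$$-q\,\frac{dt}{dq}=\frac{\rho+q\ln q}{\rho^2}=\sum_{j\ge0}\frac{\rho^j}{(j+1)(j+2)}\ge\frac{4-q}6 .$$

We also use $\int_0^1q^{s-1}\Lambda^j\,dq=j!/s^{j+1}$. Put $G=6.4\cdot10^{-4}$. For the coefficients of $a$ and $\theta$ in (9),

$$\int_1^\infty\frac{q^2\rho\Lambda}{42}\,dt\ge\frac1{252}\Big(\frac{20}{36}-\frac7{144}\Big)=0.002011\ldots>3G,$$

$$\int_1^\infty\frac{q^2\Lambda^2}{120}\,dt\ge\frac1{720}\Big(1-\frac2{27}\Big)=0.001286\ldots>2G.$$

For the coefficient of $b$, use $1/(4K)\ge(14-K)/196$. Also $t\le q^{-1/2}$, since the logarithmic mean of $q$ and 1 is at least their geometric mean. Hence

$$\begin{aligned}
\int_1^\infty\frac{q^4\Lambda^2}{4K}\,dt&\ge\frac1{1176}\int_0^1q^3\Lambda^2\,(8.239-0.863\,q^{-1/2})(4-q)\,dq\\
&=\frac1{1176}\Big[8.239\Big(\frac8{4^3}-\frac2{5^3}\Big)-0.863\Big(\frac8{3.5^3}-\frac2{4.5^3}\Big)\Big]=0.000642\ldots>G.
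\end{aligned}$$

Choose $T$ so large that these three strict inequalities also hold for the integrals over $T$. By Lemma 10, the gain in (9) then integrates over $T$ to at least $G-o(1)$.

For the other values of $p$ we use (3). We also have $Q\le e\,r^d$ for $r\le(k-2)/(k-1)$ [Sch24, Section 3.3], so $\int_{1/3}^1Q\,dp\le e(2/3)^d$ for $k\ge4$. Altogether, for large $k$ and $w$,

$$\int_0^{1/3}L(p)\,dp\ge s:=s_k+\frac{6.3\cdot10^{-4}}k .\tag{10}$$

### 4.5 Formulas with several solutions

*Proof of Theorem 2.* We use the subcube partition of [PPSZ]. Given a satisfiable formula, branch on a variable that takes both values among its solutions, and recurse until the solution is unique. Each solution $\alpha$ ends at its own leaf, where a set $D_\alpha$ of variables has been fixed, and $\sum_\alpha2^{-|D_\alpha|}=1$.

Apply Lemma 5 with $\eta=2/3$, together with (10). If fewer than $h+d$ variables remain, use $L\ge0$ instead, which loses only a constant factor. For large $k$ we have $\frac23\cdot2^{-s}\ge\frac12$, so

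$$\Pr[\text{PPSZ outputs }\alpha]\ge\big(\tfrac23\cdot2^{-s}\big)^{|D_\alpha|}\,2^{-n+sn-O(1)}\ge2^{-|D_\alpha|}\,2^{-n+sn-O(1)}.$$

Sum over $\alpha$. Since $6.3\cdot10^{-4}>1/1600$, the constant factor is absorbed for large $n$. ∎

## 5 The case $k=3$

Now $d=2$. For $r\le1/2$ we have $Q=P^2$ and $r+pQ=P$, where $P=r/p$. In this section $\delta_x=\mathbb Ef_x-Q$, and $\delta$ is its average. By (3), $\delta_x\ge-o_w(1)$. Put

$$\gamma_x=1-g_x=1-f_x+v_x .$$

The proof of Lemma 4 showed that $\gamma_x\ge0$.

### 5.1 Variables forced by a unit clause

A variable whose children are both dead costs the algorithm almost nothing, on average.

**Lemma 11.** *For every $U$, the sum of $\gamma_x(U)$ over all $x\notin U$ with $N(x)\cap U=\emptyset$ is at most $3n/\ln w$.*

*Proof.* For such an $x$ and an order $\pi$ of $U$, put

$$\Delta_x(\pi)=\sum_{y\in U}\big(f_y(U_y)-f_y(U_y\cup\{x\})\big).$$

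Wherever we insert $x$ into $\pi$, its critical clause becomes a unit clause, so the score grows by at least $1-\Delta_x(\pi)$. Let $\tilde{\mathbb E}$ denote expectation over orders of $U$ weighted by $2^{\mathrm{sc}(\pi)}$. Then $2^{g_x(U)}\ge\tilde{\mathbb E}\,2^{1-\Delta_x}$, and Jensen's inequality gives $\gamma_x(U)\le\tilde{\mathbb E}\Delta_x$.

Now fix $\pi$ and $y$, and choose $\ell=\ell_y(U_y)$ clauses that imply $y=1$. If $x$ occurs in none of them, then $y$ contributes nothing to $\Delta_x$. At most $3\ell$ variables $x$ do occur. For each of these, adding its critical clause shows that $\ell_y(U_y\cup\{x\})\le\ell+1$, so $y$ contributes at most $1/(\ell\ln w)$ to $\Delta_x$. Hence $\sum_x\Delta_x(\pi)\le3n/\ln w$ for every $\pi$. ∎

### 5.2 Regular and privileged variables

Call $x$ *regular* if $N(y)$ is disjoint from $N(x)\cup\{x\}$ for both children $y$ of $x$. Let $\beta$ be the fraction of regular variables. As in [Sch24], local irregularities produce *privileged* variables, which are forced more often.

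**Lemma 12.** *There is a set of at least $(1-\beta)n/3$ variables $u$ that satisfy $\delta_u\ge r^2(1-P)^2-o_w(1)$ for all $r\le1/2$.*

The proof is in the appendix. We also need a counterpart of Lemma 7.

**Lemma 13.** *For $r\le1/4$ and every $x$, $\operatorname{Var}\bar f_x\le4r^4+2\delta_x+o_w(1)$.*

*Proof.* Let $y,y'$ be the children of $x$. The function $2u-u^2$ is increasing on $[0,1]$, and $(r+pc)^2\le r^2+(1-r^2)c$ for $c\in[0,1]$. By Lemma 6(c), up to an error $o_w(1)$,

$$2\bar f_x-\bar f_x^2\ge2(r+pc_y)(r+pc_{y'})-\big(r^2+(1-r^2)c_y\big)\big(r^2+(1-r^2)c_{y'}\big).$$

On the right, $c_y$ and $c_{y'}$ have coefficient $rp(2-r-r^2)\ge0$, and $c_yc_{y'}$ has coefficient $p^2(2-(1+r)^2)\ge0$. By Harris's inequality, the expectation of the right side is at least its value at $c_y=c_{y'}=Q$, up to $o_w(1)$. That value is $2Q-4r^2P^2$.

Thus $\mathbb E\bar f_x^2\le4r^2P^2+2\delta_x+o_w(1)$. Subtract $(\mathbb Ef_x)^2\ge P^4-o_w(1)$, and note that $4r^2P^2-P^4=r^4(4p^{-2}-p^{-4})\le4r^4$. ∎

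### 5.3 The gain from regular variables

**Proposition 14.** *Let $M(r)=0.338r^2-0.5r^3-0.772r^4$. For $1/20\le r\le1/4$,*

$$L\ge Q+\beta M(r)-1.8r^4-o_w(1).$$

*Proof.* For regular $x$, let $A^j_x$ indicate that exactly $j$ children of $x$ are alive. For other $x$, put $A^j_x=0$. For each variable $y$, define

$$B_y=\sum_{x\text{ regular},\ y\in N(x)}\xi_x\,(1-1_{y'}),$$

where $y'$ denotes the other child of $x$. By regularity, $B_y$ does not depend on the children of $y$.

The summands of $B_y$ have mean zero and second moment $pr^2$. Those for $x$ and $\tilde x$ are orthogonal unless each of $x,\tilde x$ is a child of the other, which regularity excludes. Also $A^1_x$ is independent of $B_x$, and has mean $2rp$ for regular $x$. Therefore

$$\sum_x\mathbb EB_x^2=2pr^2\beta n,\qquad\sum_x\mathbb E(B_x-rA^1_x)^2=2pr^2(1+r)\beta n.\tag{11}$$

By (2) and $\nabla_x\gamma_y=\nabla_y\gamma_x$,

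$$\sum_y\mathbb E[\gamma_yB_y]=\sum_{x\text{ regular}}\mathbb E\Big[\gamma_x\sum_{y\in N(x)}\xi_y(1-1_{y'})\Big]=\sum_x\mathbb E\big[\gamma_x(rA^1_x-2pA^0_x)\big].$$

Since $\gamma_xA_x^0$ does not depend on $1_x$, Lemma 11 gives $0\le\sum_x\mathbb E[\gamma_xA^0_x]\le3n/(r\ln w)=o_w(1)n$. Substituting $\gamma_x=1-f_x+v_x$, we obtain

$$\sum_x\mathbb E\big[v_x(B_x-rA^1_x)\big]\ge\sum_x\Big(r\,\mathbb E[(1-f_x)A^1_x]+\mathbb E[f_xB_x]\Big)-o_w(1)n.\tag{12}$$

Put $\lambda=0.3$. We use three bounds.

- Since $1/(4\kappa)\le0.9$,
$$\kappa v_x^2\ge\lambda v_x(B_x-rA_x^1)-0.9\lambda^2(B_x-rA^1_x)^2.$$
- For regular $x$, since $f_x=1$ when both children are dead,
$$\mathbb E[(1-f_x)A^1_x]\ge2rp-(Q+\delta_x-r^2).$$
- Since $B_x$ has mean zero and does not depend on the children of $x$,
$$\lambda\,\mathbb E[f_xB_x]=\lambda\,\mathbb E[(\bar f_x-\mathbb Ef_x)B_x]\ge-0.45\operatorname{Var}\bar f_x-\tfrac59\lambda^2\,\mathbb EB_x^2.$$

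Combining these with (11), (12) and Lemma 13 gives

$$L\ge Q+(0.1-0.3r)\,\delta-1.8r^4+\beta\big[pr^2(0.338-0.162r)-0.3r(Q-r^2)\big]-o_w(1).$$

The coefficient of $\delta$ is positive. Also $Q-r^2=r^3(2-r)/p^2\le\frac{28}9r^3$, so the bracket is at least $M(r)$. ∎

### 5.4 Proof of Theorem 3

Direct integration gives

$$\int_{1/20}^{1/4}M(r)\,dr>1.108\cdot10^{-3},\qquad\int_{1/20}^{1/4}1.8r^4\,dr<3.52\cdot10^{-4}.$$

For $1/4\le r\le1/2$ we use $L\ge Q+\delta$ and Lemma 12. Here

$$\int_{1/4}^{1/2}r^2(1-P)^2\,dr\ge\frac{16}9\int_{1/4}^{1/2}r^2(1-2r)^2\,dr=\frac1{270},$$

so this range contributes at least $(1-\beta)/810\ge1.108\cdot10^{-3}(1-\beta)$, up to $o_w(1)$. For $r\ge1/2$ we use (3). Whatever the value of $\beta$, it follows that

$$\int_0^{19/20}(L-Q)\,dp\ge7.56\cdot10^{-4}-o_w(1).\tag{13}$$

If the solution is unique, apply Lemma 5 with $D=\emptyset$ and $\eta=0$, using (3) for $p>19/20$. This proves the first claim.

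For a general satisfiable formula we use the dichotomy of [SS]. Let $I$ be as in Theorem 1, and put $\chi=1.38\cdot10^{-4}$.

Suppose first that $\mathbb EI\ge\chi n$. Since $(1-s_3-\kappa)\chi>1.48\cdot10^{-5}$, Theorem 1 proves the claim for large $w$.

Otherwise, some run has $I\le\chi n$. Let $\alpha$ be its outcome, and let $D$ be the set of variables for which both values were available. Every other variable was determined by the earlier ones, so setting $D$ according to $\alpha$ leaves a uniquely satisfiable formula. We have $\int_{19/20}^1Q\,dp<4.7\cdot10^{-5}$, so for this formula and large $w$, (13) gives

$$\int_0^{19/20}L\,dp\ge s_3+7\cdot10^{-4}.$$

Lemma 5 with $\eta=1/20$ now gives savings at least

$$(1-\chi)(s_3+7\cdot10^{-4})-\chi\log_220\ \ge\ s_3+7\cdot10^{-4}-4.94\chi\ >\ s_3+1.8\cdot10^{-5}.$$

This proves the second claim. ∎

## Appendix: Proof of Lemma 12

The case distinction is adapted from [Sch24, Appendix A]. Call a variable $u$ *privileged* if one of the following holds.

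- **(A)** For some naming $N(u)=\{y,y'\}$ of its children, a clause violated by $\{u,y\}$ has at most one negative variable other than $y'$.
- **(B)** Some clause violated by $\{u\}$ has two negative variables $z,z'$, both outside $N(u)$.

**Privileged variables have a surplus.** Lemma 6 holds for every admissible choice of the sets $N(S)$, so we may choose them anew when bounding $\mathbb Ef_u$. Recall that $r=P/(1+P)$ and $p=1/(1+P)$.

In case (A), choose $N(u,y)$ to contain $y'$. Keep the label $y'$ at its depth-1 node and at this child of $y$, and give all other non-root nodes fresh labels. Conditioning on the status of $y'$ shows that, up to $o_w(1)$,

$$\mathbb Ef_u\ge r(r+pP)+pQ(r+pQP)=Q+\frac{P^2(1-P)^2}{1+P}.$$

In case (B), choose $N(u,y)=\{z,z'\}$ for both children $y$. Keep the labels of these four nodes, and give all other non-root nodes fresh labels. Conditioning on the status of $z$ and $z'$ shows that, up to $o_w(1)$,

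$$\mathbb Ef_u\ge r^2+2rpQ+p^2(r+pQ^2)^2=Q+\frac{P^2(1-P)^2(1+P^2)}{(1+P)^2}.$$

Both surpluses are at least $P^2(1-P)^2/(1+P)^2=r^2(1-P)^2$.

**There are enough privileged variables.** Suppose $x$ is not regular. Then we can name its children $y,y'$ so that $N(y)$ contains $x$ or $y'$.

If $x\notin N(y)$, then $y'\in N(y)$, and the critical clause of $y$ is violated by $\{x,y\}$. So $x$ satisfies (A).

If $x\in N(y)$, take any clause $C$ violated by $\{x,y\}$. If $C$ has at most one negative variable, then $x$ satisfies (A). Otherwise, $C$ has two negative variables outside $\{x,y\}$ and exactly one positive variable $u\in\{x,y\}$. The other member of $\{x,y\}$ is a child of $u$. If the remaining child of $u$ occurs in $C$, then $u$ satisfies (A). If it does not, then $u$ satisfies (B).

Thus every variable that is not regular is privileged or is a child of a privileged variable. Each privileged variable accounts for at most three of them. ∎
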